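# Asymptotically cylindrical translators and ancient solutions of fully nonlinear curvature flows: Classification beyond homogeneity one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the convex ancient solutions with a round cylindrical blow-down for flows in $\mathbb R^{n+1}$ driven by an elliptic $\alpha$-homogeneous curvature function, for every $\alpha>0$ outside an explicit sequence. For $\alpha>1$ they are cylinders, ovals and translators, determined by a nonnegative matrix and a vector in its kernel. For $\alpha<1$ the ovals and the non-rotational translators disappear. Above a sharp threshold only the cylinder and the bowl remain, and below it finitely many spherical harmonics enter the classification. The uniqueness statements use no symmetry of the solution and no concavity of the speed. They rest on a barrier that controls two solutions globally by their difference on a compact set, with no analysis of the tips.

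As an application, the bowl of a nondegenerate curvature function is determined by its leading-order growth when $\alpha>\frac{n-1}{n+1}$, and this fails for smaller $\alpha$. For every $\alpha>0$ it is unique in the asymptotic class proposed by Torres Santaella.

## 1. Introduction

A curvature flow moves a hypersurface of $\mathbb R^{n+1}$ inward with normal speed $\gamma(\kappa)$, where $\kappa$ is the vector of principal curvatures. Let $\Gamma\subset\mathbb R^n$ be an open convex symmetric cone containing the positive cone $\Gamma_+$. We assume that $\gamma:\Gamma\to(0,\infty)$ is smooth, symmetric and homogeneous of degree $\alpha>0$, with $\partial_i\gamma>0$, and we write $f=\gamma^{1/\alpha}$. Examples are the positive powers of the mean curvature, of the elementary symmetric polynomials and of their quotients.

By a *solution* we mean a family of closed convex sets $K_t$ whose boundaries form a smooth family of complete hypersurfaces moving in this way. We require *uniform parabolicity*, meaning that $\kappa/|\kappa|$ stays in a compact subset of $\Gamma$. This is automatic when $\overline\Gamma_+\setminus\{0\}\subset\Gamma$. A solution is *ancient* if it is defined for $t\in(-\infty,T)$, and it is a *translator* if $K_t=K_0+tV$. Its *track* is the set $\{(X,t):X\in K_t\}$. The track of a translator is convex.

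Ancient solutions are the candidate singularity models of the flow. This article determines those which look like a round cylinder from far away.

### 1.1. Background and classical examples

The basic translator is the rotationally symmetric *bowl*. Rengaswami [Re] constructed it for general speeds. When $(0,1,\dots,1)\in\Gamma$ and $\gamma(0,1,\dots,1)=1$, the bowl of unit speed is the graph of an entire convex function $u_B$, and Torres Santaella [TS, Theorem A] obtained an expansion which gives
$$u_B'(r)=r^\alpha+O(r^{-\alpha}).\tag{1.1}$$
He also proved that a convex translating graph with $u-u_B\to0$ is the bowl, and he asked whether $u-u_B=o(u_B')$ suffices [TS, Open Problem 8.1(a)]. More broadly, that problem asks what survives of the classification theory for the mean curvature flow.

In that theory, Wang [Wa] proved that the bowl is the only entire convex translator in $\mathbb R^3$, and he found non-rotational ones in higher dimensions. There are also compact examples, the ancient ovals. After the work of Brendle–Choi [BC], Angenent–Daskalopoulos–Šešum [ADS], Choi–Haslhofer–Hershkovits [CHH] and others, Bamler–Lai [BL] classified all asymptotically cylindrical ancient mean curvature flows.

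### 1.2. Results

Fix $1\le k\le n-1$ and put $m=n-k$. Assume that $\kappa_*=(0,\dots,0,1,\dots,1)$, with $k$ zeros, lies in $\Gamma$, and normalize $\gamma(\kappa_*)=1$. We write $\mathbb R^{n+1}=\mathbb R^k\times\mathbb R^{m+1}$ and $\mathcal C=\mathbb R^k\times\overline B^{m+1}_1$, and we rescale by
$$\widehat K_\tau=e^\tau K_t,\qquad e^{-(1+\alpha)\tau}=-(1+\alpha)t .$$
An ancient solution is *asymptotically cylindrical* if every sequence $\tau_i\to-\infty$ has a subsequence along which $\widehat K_{\tau_i}$ converges locally to a rotation of $\mathcal C$. The rotation may depend on the sequence. When $\widehat K_\tau$ is close to $\mathcal C$, we write its boundary over a large region as
$$\{(y,(1+v(y,\omega,\tau))\,\omega)\},\qquad y\in\mathbb R^k,\ \omega\in\mathbb S^m .$$

Only the existence statements use the following condition, which holds for $H^\alpha$ and $|A|^\alpha$.

**(E)** $\overline\Gamma_+\setminus\{0\}\subset\Gamma$, the function $f$ is convex or concave, and $f(\kappa_1^{-1},\dots,\kappa_n^{-1})^{-1}$ is concave on $\Gamma_+$.

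**Theorem A.** *Let $\alpha>1$ and let $K$ be asymptotically cylindrical. After a rigid motion, $K$ is $O(m+1)$-invariant and $\widehat K_\tau\to\mathcal C$. There are a symmetric $k\times k$ matrix $S\ge0$ and a vector $b\in\ker S$ such that*
$$D_y^2v=-e^{(\alpha-1)\tau}(S+o(1)),\qquad K_t+x=K_{t+\langle b,x\rangle}\quad\text{for }x\in\ker S .$$

1. *The pair $(S,b)$ determines $K$ up to a translation in space and time.*
2. *If $b=0$, then $K$ is the product of $\ker S$ with a compact solution. If $b\ne0$, then $K$ is a translator with velocity $b/|b|^2$.*
3. *Under (E), every such pair $(S,b)$ occurs.*

Thus, under (E), the unit-speed translators with this blow-down that contain no line are classified up to congruence by $k-1$ positive numbers, the nonzero eigenvalues of $S$. For $\alpha<1$ the picture is different. Put
$$\alpha_\ell=\frac{m}{(\ell-1)(\ell+m)}\quad(\ell\ge2),\qquad\text{so that }\ \alpha_2=\frac m{m+2}.$$

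**Theorem B.** *Let $\alpha<1$, $\alpha\notin\{\alpha_2,\alpha_3,\dots\}$, and let $K$ be asymptotically cylindrical. After a rotation, $\widehat K_\tau\to\mathcal C$.*

1. *If $\alpha>\alpha_2$, then $K$ is a shrinking cylinder or the product of $\mathbb R^{k-1}$ with a bowl.*
2. *Let $\alpha<\alpha_2$, and consider solutions with convex track. There is $b\in\mathbb R^k$ with $K_t+x=K_{t+\langle b,x\rangle}$ for all $x\in\mathbb R^k$. Two solutions with the same $b$ either differ by a translation in space and time, or satisfy*
$$v_1-v_2=e^{(1-\alpha/\alpha_\ell)\tau}\,(Y(\omega)+o(1))$$
*for a spherical harmonic $Y\ne0$ of some degree $\ell\ge2$ with $\alpha<\alpha_\ell$. Under (E), for each given solution every such $Y$ occurs.*

In particular, for these $\alpha$ every asymptotically cylindrical translator with $k\geq2$ contains a line. Wang's non-rotational examples therefore have asymptotically cylindrical analogues for $\alpha>1$, but none for these $\alpha<1$.

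The last result has no exceptional values of $\alpha$ apart from the threshold in parts 2 and 3, and it does not assume uniform parabolicity.

**Theorem C.** *Let $(0,1,\dots,1)\in\Gamma$ and $\gamma(0,1,\dots,1)=1$. Let $u:\mathbb R^n\to\mathbb R$ be a smooth convex function whose graph has $\kappa\in\Gamma$ and translates with velocity $e_{n+1}$.*

1. *For every $\alpha>0$, if $u-u_B=o(|x|^\alpha)$, then $u-u_B$ is constant.*
2. *If $\alpha>\frac{n-1}{n+1}$ and $u/u_B\to1$, then the graph of $u$ is a translate of the bowl.*
3. *If $\alpha<\frac{n-1}{n+1}$ and (E) holds, there are such functions with $u/u_B\to1$ that are not rotationally symmetric.*

Part 1 answers [TS, Open Problem 8.1(a)] for smooth nondegenerate curvature functions on convex cones.

### 1.3. Related results

For nonlinear speeds with $\alpha=1$, under convexity or concavity assumptions, Bourni–Langford [BoL] and Cogo–Lynch–Vičánek Martínez [CLV] characterized the bowl among uniformly two-convex solutions, and Lynch [Ly] classified the Type I solutions. Sheng–Zhu [SZ] relate noncollapsing to the region swept out by the flow.

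For $\alpha\neq1$, Chen [Ch] determined the blow-down of entire convex $H^\alpha$-translators in $\mathbb R^3$ when $\alpha>\frac12$. Risa–Sinestrari [RS] constructed ancient ovals for high powers of the curvature. Families indexed by harmonics, as in Theorem B(2), were found by Choi–Sun [CS] for curves and by Choi–Choi–Kim [CCK] for translating surfaces of Gauss curvature flows.

### 1.4. Relation to previous work

The form of the invariants $(S,b)$ is modelled on [BL], and the comparison of two solutions through the leading mode of their difference comes from [ADS, BL]. The cone argument of Section 4 is of Merle–Zaag type [MZ], and the shooting in Section 6 is Ważewski's method.

The new ingredient is Proposition 3.1, a two-point maximum principle in the spirit of Andrews [An2]. It replaces the monotonicity formula, the shrinker barriers and the analysis of the tips. Its barrier is a Minkowski combination of one solution with a fixed long ellipsoid, with a weight that depends on the point.

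### 1.5. Organization

Section 2 fixes the notation and Section 3 constructs the barrier. Section 4 finds the leading term of the difference of two solutions. Sections 5 and 6 prove Theorems A and B, and Section 7 proves Theorem C. Section 8 lists the cases that remain open.

## 2. Preliminaries

### 2.1. The speed

We regard $f$ as a function of symmetric matrices. It is monotone because $\Gamma$ is convex. If $A,A'$ are second fundamental forms of two solutions, $c\ge0$ and $s>0$, then
$$A'\le cA+sI\quad\Longrightarrow\quad f(A')\le cf(A)+Cs .\tag{2.1}$$
Indeed, $f(A+sI)\le f(A)+Cs$ holds for $s\le|A|$ by uniform parabolicity, and for $s\ge|A|$ by monotonicity.

The rescaled boundary moves with outward velocity $\langle X,\nu\rangle-f^\alpha$, where $\nu$ is the outward normal. The set $\mathcal C$ is stationary.

Suppose that $K$ has convex track and that $\widehat K_\tau\supset B_{1/2}$ for all early times. At those times,
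$$f\ge c/\langle X,\nu\rangle\quad\text{on }\partial\widehat K_\tau.\tag{2.2}$$
To see this, work without rescaling. Let $X\in\partial K_t$ and $h=\langle X,\nu\rangle$. The point $2h\nu$ lies in $K_{t'}$ for some $t'<t$ with $t-t'\le Ch^{1+\alpha}$. The supporting hyperplane of the track at $(X,t)$ gives $h\le\gamma\cdot(t-t')$, which is (2.2). The same argument works on any compact time interval, with the origin at any point interior to the slices.

A pair of solutions is *admissible* if $\alpha\ge1$, or if at least one of the two satisfies (2.2). A pair containing a shrinking cylinder or an asymptotically cylindrical translator is always admissible.

### 2.2. A weighted distance

Let $\langle X\rangle=(1+|X|^2)^{1/2}$, and let $q\ge2$ be a constant to be fixed in Section 3. For closed convex sets containing a ball $B_r$, put
$$N_K(X)=\min\{s\ge1:X\in sK\},\qquad \mathcal D(K,K')=\sup_X\frac{|N_K(X)-N_{K'}(X)|}{\langle X\rangle^q}.$$
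This is a bounded, rotation invariant metric, and it induces local Hausdorff convergence. If $\varepsilon\ge\mathcal D(K,K')$, then
$$\frac{X}{1+\varepsilon\langle X\rangle^q}\in K'\quad\text{for all }X\in K.\tag{2.3}$$
Conversely, (2.3) implies $N_{K'}-N_K\le C_r\varepsilon\langle X\rangle^q$ everywhere. One applies it to $X/N_K(X)$ and uses $N_K\le C_r\langle X\rangle$.

Suppose that $K^1,K^2$ are within a small distance $\eta$ of $\mathcal C$, and let $\varrho=\eta^{-1/(2q)}$. Over $|y|\le4\varrho$ their boundaries are graphs, and
$$|v_i|\le C\eta\langle y\rangle^q,\qquad|v_1-v_2|\le C\,\mathcal D(K^1,K^2)\langle y\rangle^q.\tag{2.4}$$
For this, apply (2.3) to a boundary point over $y$, and take a convex combination with $(2y,0)$ to return to the same $y$. By convexity, $v_i$ is concave in $y$.

### 2.3. The linearized operator

The graph function solves $\partial_\tau v=\mathcal Lv+\mathcal N(v,\nabla v,\nabla^2v)$. Here $\mathcal N$ is smooth near $0$, vanishes there to second order and does not depend on $y$, and
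$$\mathcal L=a\Delta_y-y\cdot\nabla_y+\tfrac\alpha m\Delta_\omega+1+\alpha,\qquad a=\partial_1\gamma(\kappa_*)>0 .$$
The operator $\mathcal L$ is self-adjoint in $L^2(e^{-|y|^2/2a}dy\,d\omega)$. The product of a Hermite polynomial of degree $j$ and a spherical harmonic of degree $\ell$ has eigenvalue $1+\alpha-j-\alpha\ell(\ell+m-1)/m$. The nonnegative eigenvalues are the following.

| Eigenfunction | Eigenvalue |
|---|---|
| Hermite polynomial of degree $j\le1+\alpha$ | $1+\alpha-j$ |
| $\langle z_0,\omega\rangle$ | $1$ |
| $\langle\Omega y,\omega\rangle$ (rotation of the axis) | $0$ |
| $Y(\omega)$ of degree $\ell\ge2$, when $\alpha\le\alpha_\ell$ | $1-\alpha/\alpha_\ell$ |

Let $\mathcal P$ be the span of these functions. Choose $\mu_0\in(0,1]$ so that all other eigenvalues are at most $-\mu_0$.

A concave Hermite polynomial of degree $j\ge3$ vanishes, because its Hessian has a sign and has mean zero. The Hermite polynomials of degree two are
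$$\varphi_S=-\tfrac12\left(\langle Sy,y\rangle-a\operatorname{tr}S\right).$$

## 3. The barrier

For two rescaled solutions we write $\mathcal D(\tau)=\mathcal D(\widehat K^1_\tau,\widehat K^2_\tau)$.

**Proposition 3.1.** *There are $q,L,C$ and $\eta_0>0$ such that the following hold for an admissible pair on $[\tau,\tau']$.*

*(a) If both solutions contain $B_r$, then $\mathcal D(\tau')\le C_re^{\beta_r(\tau'-\tau)}\mathcal D(\tau)$.*

*(b) If both stay within $\eta_0$ of $\mathcal C$, and $\mathfrak d=\sup_{|y|\le L}|v_1-v_2|$, then*
$$\mathcal D(\tau')\le Ce^{-(\tau'-\tau)}\mathcal D(\tau)+C\sup_{\sigma\in[\tau,\tau']}e^{-(\tau'-\sigma)}\mathfrak d(\sigma).$$

*The constants depend on the solutions only through (2.1) and (2.2).*

*Proof.* We drop the hats and divide the proof into four steps.

*Step 1. The barrier.* Let $E=\{\|e\|_E\le1\}$ be an ellipsoid, and let $\theta=\varepsilon e^{\beta(\sigma-\tau)}\langle X\rangle^q$. The choices are as follows.

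- In (a), $E=\overline B_{r/3}$, the rate $\beta\ge q$ is large, and $\varepsilon>2\mathcal D(\tau)$.
- In (b), $\|(y,z)\|_E^2=q^{-2}|y|^2+9|z|^2$, $\beta=-1$, and $\varepsilon>2\mathcal D(\tau)+3\sup_\sigma e^{\sigma-\tau}\mathfrak d(\sigma)$.

In (b) we take $q\ge4$ and $L=q^{p}$ with $p=3\max\{\alpha,1/\alpha\}$. We take $\eta_0$ so small that, for $i=1,2$,
$$K^i\supset\{|y|\le L,\ |z|\le\tfrac34\},\qquad K^i\cap\{|X|\ge L\}\subset\{|z|\le2|X|/L\}.\tag{3.1}$$
In both cases $2E$ lies in the interior of $K^2$. We claim that
$$Y=\frac{X+\theta(X,\sigma)e}{1+\theta(X,\sigma)}\in\operatorname{int}K^2_\sigma\qquad\text{for all }X\in K^1_\sigma,\ e\in E.\tag{3.2}$$
Taking $e=0$ and then exchanging the two solutions proves the proposition.

At $\sigma=\tau$, the point $Y$ is a convex combination of $X/(1+\theta/2)\in K^2$ and $2e$, so (3.2) holds. In case (b), it also holds at all times for $|X|\le L$. Indeed, $X=X'+(0,z')$ with $X'\in K^2$ and $|z'|\le\mathfrak d\le\theta/3$, and then $e+(0,z')/\theta\in2E$. Moreover, $Y$ approaches $E$ as $|X|\to\infty$.

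Hence, if (3.2) fails, there is a first time at which $Y\in\partial K^2$ for some $X$ and $e$. In case (b) we have $|X|>L$.

*Step 2. Inequalities at the contact point.* Let $\nu$ and $A_2$ be the normal and the second fundamental form of $K^2$ at $Y$. Put $\vartheta=\theta/(1+\theta)$ and $g=\log\theta$, so that $Y=X-\vartheta(X-e)$ and $D\vartheta=\vartheta(1-\vartheta)Dg$. Put also
$$h=\langle Y,\nu\rangle,\quad h_E=\langle e,\nu\rangle,\quad d=\langle X-e,\nu\rangle,\quad G=h-h_E=(1-\vartheta)d,\quad \varkappa=d\,|Dg| .$$
The point $e$ maximizes $\langle\cdot,\nu\rangle$ on $E$. Hence $G\ge h/2$, and the second fundamental form of $E$ at $e$ is $h_E\|\cdot\|_E^2$.

Varying $X$, we find
$$(1-\vartheta)(\nu-\vartheta d\,Dg)=\mu\nu_1,\qquad\mu=(1-\vartheta)\mu'\ge0,\tag{3.3}$$
where $\nu_1$ is the normal of $K^1$ at $X$. Let $A_1$ be the second fundamental form there, and let $f_i=f(A_i)$. If $X$ is an interior point, then $\mu=0$, and we put $\nu_1=\nu$, $A_1=0$ and $f_1=0$. From (3.3),
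$$|\mu'-1|\le\vartheta\varkappa,\qquad|\nu_1-\nu|\le2\vartheta\varkappa .$$

Let $X$ move in time with velocity $X-f_1^\alpha\nu_1$, with $e$ fixed. Since the contact is the first one, $\langle\dot Y,\nu\rangle\ge h-f_2^\alpha$. By (3.3),
$$\langle\dot Y,\nu\rangle=h-\vartheta h_E-\mu f_1^\alpha-\vartheta G\Lambda,\qquad\Lambda=(\partial_\sigma+X\cdot D)g .$$
Therefore
$$f_2^\alpha\ge\mu f_1^\alpha+\vartheta G\Lambda.\tag{3.4}$$
Here $\Lambda\ge\beta$ in (a), and $\Lambda\ge q/2-1\ge q/4$ in (b).

Next, let $O$ be a rotation with $O\nu=\nu_1$ and $\|O-I\|=|\nu_1-\nu|$, and let $s\in[0,1]$. For a unit vector $V\perp\nu$, put
$$W=sOV,\qquad U=\frac{V-W}\vartheta+W+(1-\vartheta)(W\cdot Dg)(X-e).$$
Since $W\perp\nu_1$, (3.3) gives $W\cdot\nu=\vartheta d\,(W\cdot Dg)$, and hence $U\perp\nu$.

Move $X$ along a geodesic of $\partial K^1$ with velocity $W$, or along a line if $X$ is interior. Move $e$ along a geodesic of $\partial E$ with velocity $U$. Then $Y'=V$ and
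$$-\langle Y'',\nu\rangle=\mu A_1(W,W)+\vartheta h_E\|U\|_E^2+2(W\cdot D\vartheta)(W\cdot\nu)+d\,D^2\vartheta(W,W).$$
The last two terms add up to $\vartheta G\,D^2\theta(W,W)/\theta$, and $|D^2\theta|\le q^2\theta\langle X\rangle^{-2}$. The curve $Y$ stays in $K^2$, so $A_2(V,V)\le-\langle Y'',\nu\rangle$. By (2.1),
$$f_2\le\mu s^2f_1+C\vartheta\mathcal E,\qquad\mathcal E=h_E\max_V\|U\|_E^2+q^2G\langle X\rangle^{-2}.\tag{3.5}$$

*Step 3. The choice of $s$.* If $\alpha\ge1$, take $s^{2\alpha}=\min\{1,\mu'^{\,1-\alpha}\}$, with $s=1$ if $\mu'=0$. Then $(\mu's^2)^\alpha\le\mu'$, and the convexity of $x\mapsto x^\alpha$ turns (3.5) into
$$f_2^\alpha\le(1-\vartheta)(\mu's^2f_1)^\alpha+\vartheta(C\mathcal E)^\alpha\le\mu f_1^\alpha+C\vartheta\mathcal E^\alpha .$$
Together with (3.4), this gives
$$\Lambda\le C\mathcal E^\alpha/G.\tag{3.6}$$

If $\alpha<1$, take $s^{2\alpha}=\min\{1,\mu^{1-\alpha}\}$. Then $F=\mu s^2f_1$ satisfies $F^\alpha\le\mu f_1^\alpha<f_2^\alpha$. It follows that $f_2^\alpha\le F^\alpha+f_2^{\alpha-1}(f_2-F)$, and so $G\Lambda\le Cf_2^{\alpha-1}\mathcal E$.

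We claim that $f_2\ge c/h$. This is clear if $K^2$ satisfies (2.2), so assume that $K^1$ does. Note that $\varkappa\le Cq$, and fix a small $c_0>0$.

- If $q\vartheta\ge c_0$, then (3.4) and $\Lambda\ge q/4$ give $f_2\ge c$, which suffices because $h\ge c$.
- If $q\vartheta\le c_0$, then $\mu\ge\frac12$ and $\langle X,\nu_1\rangle\le d+h_E+2q\vartheta d\le Ch$. Hence $f_2^\alpha\ge\mu f_1^\alpha\ge ch^{-\alpha}$.

Since $h\le2G$, we obtain
$$\Lambda\le C\mathcal E/G^\alpha.\tag{3.7}$$

With either choice of $s$ we have $1-s\le C\vartheta(1+\varkappa)$. Consequently,
$$|V-W|/\vartheta+|W|\le C(1+\varkappa).\tag{3.8}$$

*Step 4. Conclusion.* In (a), we have $G\ge r/3$ and $G\le|X|+r$, and (3.8) bounds $\mathcal E$ in terms of $q$ and $r$. Then (3.6) or (3.7) bounds $\Lambda$ independently of $\beta$. This is a contradiction for large $\beta$.

In (b), all the constants above are independent of $q$. Write $\nu=(\nu_y,\nu_z)$. By (3.1),
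$$G\ge c(1+L|\nu_y|),\qquad h_E\le1+q|\nu_y|,\qquad\varkappa\le q(|\nu_y|+2/L).$$
The last term of $U$ has $E$-norm at most $\frac q{|X|}\big(\frac{|X|}q+\frac{6|X|}L+1\big)\le C$. Also $q^2G\langle X\rangle^{-2}\le q^2/L\le1$. Hence $\mathcal E\le C(1+q|\nu_y|)^3$.

Since $|\nu_y|\le1$, we have $(1+q|\nu_y|)^p\le2^p(1+L|\nu_y|)$. So (3.6) or (3.7) gives $\Lambda\le C$, which contradicts $\Lambda\ge q/4$ when $q$ is large. ∎

Part (a) applies after any change of origin in space and time. Therefore two solutions forming an admissible pair that agree at one time agree at all later times.

## 4. The difference of two solutions

Throughout this section the pairs are admissible. We put $w=v_1-v_2$ and $D(\tau)=\sup_{[\tau-1,\tau]}\mathcal D$. Both parts of Proposition 3.1 also hold for $D$.

### 4.1. The linear regime

We use the small perturbation theorem of Y. Wang [YW, Corollary 1.2]. It concerns a degenerate parabolic equation that is smooth and uniformly parabolic near the jets of a smooth solution. It says that any viscosity solution sufficiently close to that solution in $C^0$ is close to it in $C^2$ and bounded in $C^{2,1/2}$, on a smaller parabolic cylinder. To apply it, we extend $\gamma$ monotonically by $\inf\{\gamma(B):B\in\Gamma,\ B\ge A\}$.

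Let $\eta(\tau)$ be a small constant, or a small function of the form $Ce^{c\tau}$ with $0<c\le1$. Suppose that, for each $\tau$ considered, both solutions are within $\eta(\tau)$ of $\mathcal C$ on $[\tau-2,\tau]$. Let $\chi$ be a standard cutoff equal to $1$ for $|y|\le\varrho/2$ and to $0$ for $|y|\ge\varrho=\eta^{-1/(2q)}$. Let $\xi$ be the projection of $\chi w$ onto $\mathcal P$, and let $\zeta=\|\chi w-\xi\|$.

**Lemma 4.1.** *On $|y|\le2\varrho$ we have $|\nabla^jv_i|\le C_j\eta\langle y\rangle^q$ and $|\nabla^jw|\le C_jD\langle y\rangle^q$. Moreover,*
$$|\xi|+\zeta\le CD,\qquad|\xi'-\mathcal L\xi|\le C\eta D,\qquad\zeta'\le-\mu_0\zeta+C\eta D,\tag{4.1}$$
*and $\mathfrak d(\tau)\le C\sup_{[\tau-1,\tau]}(|\xi|+\zeta)$.*

*Proof.* Undo the rescaling near a given point, keeping the radius of the cylinder equal to $1$ at the final time. This removes the drift $y\cdot\nabla$. By (2.4), the small perturbation theorem and the Schauder estimates, the bounds for $v_i$ follow.

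The function $w$ then solves a linear uniformly parabolic equation with smooth coefficients. Interior estimates give the bounds for $\nabla^jw$ and for $\mathfrak d$.

Finally, $|\mathcal N(v_1)-\mathcal N(v_2)|\le C\eta D\langle y\rangle^{2q}$, and the terms containing derivatives of $\chi$ have norm at most $Ce^{-c\varrho^2}D$. Hence $\|(\partial_\tau-\mathcal L)(\chi w)\|\le C\eta D$, which gives (4.1). ∎

**Lemma 4.2.** *There are $C_1$, $T$ and $\eta_1$ such that, if $\eta\le\eta_1$ on $[\tau,\tau+T]$, then*
$$D(\tau+T)\le\tfrac18D(\tau)+C_1|\xi(\tau+T)|,\qquad|\xi(\tau+T)|\ge|\xi(\tau)|-C\,(\max\eta)\,D(\tau).\tag{4.2}$$

*Proof.* By Proposition 3.1(a), $D\le C_TD(\tau)$ on the interval. Since $\mathcal L\ge0$ on $\mathcal P$, (4.1) gives
$$|\xi(\sigma)|\le|\xi(\tau+T)|+C_T(\max\eta)D(\tau),\qquad\zeta(\sigma)\le\big(Ce^{-\mu_0(\sigma-\tau)}+C_T\max\eta\big)D(\tau).$$
These bound $\mathfrak d(\sigma)$ for $\sigma\ge\tau+1$, and $\mathfrak d\le CD(\tau)$ before that time. Proposition 3.1(b) now gives
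$$D(\tau+T)\le\big(Ce^{-\mu_0T}+C_T\max\eta\big)D(\tau)+C|\xi(\tau+T)|.$$
We choose first $T$ large and then $\eta_1$ small. ∎

Lemma 4.2 shows that cones are preserved forward in time. If $D(\tau)\le M|\xi(\tau)|$ with $M\ge4C_1$, and $\eta$ is small in terms of $M$, then the same inequality holds at $\tau+T$. By (4.1) and Proposition 3.1(a),
$$D\le C_M|\xi|\quad\text{at all later times at which }\eta\text{ remains that small}.\tag{4.3}$$

### 4.2. Ancient solutions lie in the cone

We say that $K$ is *$\varepsilon$-cylindrical up to $\tau_0$* if, for each $\tau\le\tau_0$, there is a rotation $R$ such that $\widehat K$ is within $\varepsilon$ of $R\mathcal C$ on $[\tau-T-3,\tau]$. By Proposition 3.1(a), an asymptotically cylindrical solution has this property for every $\varepsilon>0$, once $\tau_0$ is sufficiently negative.

**Proposition 4.3.** *There is $\varepsilon>0$ with the following property. If $K^1,K^2$ are $\varepsilon$-cylindrical up to $\tau_0$, both with $R=I$ at $\tau_0$, then*
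$$D(\tau_0)\le4C_1|\xi(\tau_0)|$$
*for any choice of $\eta\le\eta_1$ allowed in Lemma 4.1.*

*Proof.* We take $\eta_1$ small and $\varepsilon\ll\eta_1$. Changing $\eta$ changes $\xi$ by at most $C\eta_1D$. So it suffices to prove $D\le2C_1|\xi|$ with $\eta\equiv\eta_1$.

Let $\tau_j=\tau_0-jT$ and $D_j=D(\tau_j)$. Let $R_j$ be the rotation for $K^1$ at $\tau_j$. Consecutive cylinders are $2\varepsilon$-close, so we can arrange $|R_{j+1}-R_j|\le C\varepsilon$. Let $\xi_j$ be the projection at time $\tau_j$ in the frame $R_j$. On each of the time windows both solutions are $\varepsilon$-close to fixed cylinders, so
$$D_{j+1}\le D_j+4\varepsilon.\tag{4.4}$$

Assume that $2C_1|\xi_j|<D_j\le6\varepsilon$. Then both solutions are within $9\varepsilon$ of $R_j\mathcal C$ on the $j$-th window, and Lemma 4.2 applies. Its first inequality gives $D_{j+1}\ge4D_j$, and then (4.4) gives $D_{j+1}\le6\varepsilon$.

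Its second inequality bounds the projection at time $\tau_{j+1}$, in the frame $R_j$, by $(\frac1{8C_1}+C\eta_1)D_{j+1}$. Passing to the frame $R_{j+1}$ changes $w$ on $|y|\le\varrho$ by at most $C(\eta_1)\,\varepsilon\|w\|_{C^1}\le C(\eta_1)\,\varepsilon D_{j+1}$. Hence $2C_1|\xi_{j+1}|<D_{j+1}$.

We have $D_0\le2\varepsilon$. If $D_0>2C_1|\xi_0|$, induction gives $4^jD_0\le6\varepsilon$ for all $j$, which is impossible. ∎

### 4.3. Exponential convergence

We say that $K$ *converges exponentially* if $\mathcal D(\widehat K_\tau,\mathcal C)\le Ce^{c\tau}$ for some $c>0$. By Proposition 3.1(b), it is enough that $\widehat K_\tau\to\mathcal C$ with an exponential rate on $|y|\le L$.

**Proposition 4.4.** *Let $K$ be asymptotically cylindrical. Assume that $\alpha\notin\{1,\alpha_2,\alpha_3,\dots\}$, or that $\alpha=k=1$ and $K$ is a translator. Then $K$ converges exponentially after a rotation.*

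*Proof.* Let $\delta(\tau)$ be the minimum over rotations $R$ of the quantity $D(\tau)$ for the pair $(K,R\mathcal C)$. We may assume that $\delta>0$ at all early times, since otherwise $K$ is a cylinder. Let $\lambda_1$ be the least positive eigenvalue of $\mathcal L$. We claim that
$$\limsup_{\tau\to-\infty}\frac{\delta(\tau-s)}{\delta(\tau)}\le Ce^{-\lambda_1s}\qquad(s>0),\tag{4.5}$$
with $C$ independent of $s$. Iterating (4.5) for one large $s$ gives $\delta\le Ce^{c\tau}$. The minimizing cylinders at times $\tau$ and $\tau-1$ are then $Ce^{c\tau}$-close, so they converge exponentially, and the proposition follows.

To prove (4.5), let $\tau_i\to-\infty$ and $\delta_i=\delta(\tau_i)$, and use the minimizing frames at $\tau_i$. Choose $s_i\to\infty$ and $\eta_i\to0$, with $\eta_is_i\to0$, so that Lemma 4.1 applies with $\eta=\eta_i$ on $[\tau_i-s_i,\tau_i]$. By Proposition 4.3 and (4.1), $D\le C|\xi|\le C\delta_i$ on these intervals. Along a subsequence,
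$$\delta_i^{-1}v(\cdot,\tau_i+\sigma)\to v_\infty=e^{\sigma\mathcal L}\psi\quad(\sigma\le0),\qquad\psi\in\mathcal P,\quad|\psi|\le C .$$

The function $v_\infty$ is concave in $y$ for every $\sigma\le0$. As $\sigma\to-\infty$, the Hermite component of highest degree dominates $D_y^2v_\infty$. By Section 2.3, no component of degree $j\ge3$ is present. If $\alpha\notin\{1,\alpha_2,\dots\}$, the neutral part of $\psi$ is therefore a rotation $\langle\Omega y,\omega\rangle$.

If $\alpha=k=1$ and $K$ translates in the direction $e$, then $\langle\nu,e\rangle\le0$. This forces the angle between $e$ and the axis to be $O(\delta_i)$. After orienting the axis, it also gives a constant lower bound for $\partial_yv_\infty$. So $\psi$ has no quadratic part, and we reach the same conclusion.

Now tilt the cylinders by $\delta_i\Omega$. The limit becomes $v_\infty-\langle\Omega y,\omega\rangle$, whose norm is at most $Ce^{\lambda_1\sigma}$. Proposition 4.3, applied to the tilted cylinders at time $\tau_i-s$, gives (4.5). ∎

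**Proposition 4.5.** *Let $\alpha>0$, and let $K^1\ne K^2$ converge exponentially. Then there is an eigenfunction $\varphi\ne0$ of $\mathcal L$, with eigenvalue $\lambda>0$, such that*
$$e^{-\lambda\tau}w\to\varphi\ \text{ in }C^\infty_{\rm loc},\qquad\partial_\tau w=O(e^{\lambda\tau})\ \text{ locally}.$$

We call $\varphi$ the *leading term* of $w$.

*Proof.* By forward uniqueness, $D>0$ at all early times. Take $\eta=Ce^{c\tau}$. Proposition 4.3 and (4.1) give $\xi\ne0$ and $\xi'=(\mathcal L+B(\tau))\xi$, with a matrix $B=O(e^{c\tau})$.

By Levinson's theorem [CL, Chapter 3], every nonzero solution of an integrable perturbation of a constant diagonalizable system with real spectrum has the form $e^{\lambda\tau}(\varphi+o(1))$, with $\varphi\neq0$ in the $\lambda$-eigenspace. Here $\lambda>0$, because $D\to0$.

Integrating the last inequality of (4.1) gives $\zeta=O(e^{(\lambda+c)\tau})$. The derivative bounds of Lemma 4.1 and the equation for $w$ complete the proof. ∎

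## 5. Classification

In this section we prove Theorems A and B, apart from their existence statements.

### 5.1. Translations

Let $K$ converge exponentially. Its unrescaled radius is $r(x,\omega,t)=e^{-\tau}(1+v(e^\tau x,\omega,\tau))$, so
$$\nabla_xr=\nabla_yv,\qquad\partial_tr=e^{\alpha\tau}(\partial_\tau v+y\cdot\nabla_yv-v-1).\tag{5.1}$$
Translations of $K$ also converge exponentially, and they change $v$ locally as follows.

- Translation by $z_0\in\mathbb R^{m+1}$ adds $e^\tau(\langle z_0,\omega\rangle+o(1))$.
- Replacing $K_t$ by $K_{t+t_0}$ adds $-e^{(1+\alpha)\tau}(t_0+o(1))$.
- Translation by $x_0\in\mathbb R^k$ adds $v(y-e^\tau x_0,\omega,\tau)-v(y,\omega,\tau)$.

Thus a leading term $\langle z_0,\omega\rangle$, or a constant one, can be removed by translating one solution of the pair. The constants have the largest eigenvalue. So once a constant leading term is removed, the two solutions coincide.

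**Lemma 5.1.** *Let $K$ converge exponentially, with convex track if $\alpha<1$. Let $\mathcal V\subset\mathbb R^k$ be a subspace such that translation by any $x\in\mathcal V$ changes $v$ by $o(e^{\max\{\alpha,1\}\tau})$. Then there is $b\in\mathcal V$ with*
$$K_t+x=K_{t+\langle b,x\rangle}\qquad(x\in\mathcal V).\tag{5.2}$$
*Whenever (5.2) holds,*
$$\partial_xv=\langle b,x\rangle e^{\alpha\tau}(1+o(1))\qquad(x\in\mathcal V).\tag{5.3}$$
*If two solutions satisfy (5.2) with the same $b$, the leading term of their difference is constant along $\mathcal V$.*

*Proof.* The only eigenvalue above $\max\{\alpha,1\}$ is $1+\alpha$. By Proposition 4.5, $K+x$ therefore coincides with a unique time shift of $K$. The shift is additive in $x$. It is smooth near $x=0$ because $\partial_tr<0$, and so it is linear. This proves (5.2).

Differentiating (5.2) gives $\partial_xr=-\langle b,x\rangle\partial_tr$, and (5.1) gives (5.3). For a difference it gives
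$$\partial_xw=-\langle b,x\rangle e^{\alpha\tau}(\partial_\tau w+y\cdot\nabla_yw-w)=o(e^{\lambda\tau}).\qquad∎$$

### 5.2. Proof of Theorem A, parts 1 and 2

By Proposition 4.4, we may assume that $K$ converges exponentially.

Firstly, we prove the symmetry. For $g\in O(m+1)$, the difference between $gK$ and $K$ has mean zero in $\omega$. Since $\alpha>\alpha_2$, its leading term can only be of the form $\langle z_0,\omega\rangle$. For $g=-I$ we remove this term by translating $K$ in $\mathbb R^{m+1}$, which makes $v$ even in $\omega$. Then the difference is even for every $g$, and so it vanishes.

Next, we compare $K$ with the cylinder. The leading term of $v$ is a concave Hermite polynomial, so it has degree at most two. Hence
$$v=e^{(\alpha-1)\tau}(\varphi_S+o(1))\quad\text{in }C^\infty_{\rm loc}$$
for some $S\ge0$, possibly zero. Translation by $x_0\in\mathbb R^k$ therefore adds
$$e^{\alpha\tau}(\langle Sx_0,y\rangle+o(1))\tag{5.4}$$
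to $v$. Lemma 5.1 with $\mathcal V=\ker S$ provides $b$. The pair $(S,b)$ is unchanged by translations in $x$ and $t$.

Now let two symmetric solutions have the same $(S,b)$. Their difference is $o(e^{(\alpha-1)\tau})$, so its leading term is linear in $y$ or constant. By Lemma 5.1, a linear leading term vanishes on $\ker S$. It is thus of the form $\langle Sx_0,y\rangle$, and (5.4) removes it. A time shift then makes the two solutions equal. This proves part 1.

Finally, at early times $v$ is smaller on the unit sphere of $\operatorname{ran}S$ than at $y=0$. By convexity, the section of $K_t$ orthogonal to $\ker S$ is compact. Together with (5.2), this proves part 2. ∎

### 5.3. Proof of Theorem B, apart from existence

Again $K$ converges exponentially after a rotation.

Let $\alpha_2<\alpha<1$. The positive eigenvalues are $\alpha$, $1$ and $1+\alpha$. Comparison with the cylinder gives $e^{-\alpha\tau}v\to\langle b,y\rangle$ for some $b\in\mathbb R^k$.

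If $b=0$, let $K'$ be the cylinder. Otherwise, let $K'$ be the product of $\mathbb R^{k-1}$ with the bowl of the speed $\gamma(0,\dots,0,\cdot)$ in $\mathbb R^{m+2}$, placed and dilated so that its velocity is $b/|b|^2$. By (1.1) and the first paragraph of Section 7, this is a solution that converges exponentially. By (5.3), its graph function has the same limit.

The pair $(K,K')$ is admissible, and its leading term can only be $\langle z_0,\omega\rangle$ or a constant. Both are removed by translations, which proves part 1.

Now let $\alpha<\alpha_2$, and let the tracks be convex. Since $\nabla_yv\to0$, translation by $x\in\mathbb R^k$ changes $v$ by $o(e^\tau)$. Lemma 5.1 applies with $\mathcal V=\mathbb R^k$ and provides $b$.

If two solutions have the same $b$, the leading term of their difference is independent of $y$, so it is a spherical harmonic. If its degree is at most one, the solutions differ by a translation. Otherwise we are in the second alternative of part 2. ∎

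## 6. Existence

In this section we assume (E). We use two known facts about closed strictly convex solutions.

- They remain smooth and strictly convex as long as they enclose a ball [AMZ].
- If the solution starts at time $t_0$, then $(t-t_0)^{\alpha/(1+\alpha)}\gamma$ is nondecreasing at each fixed normal [An1]. Equivalently, the support function is concave in $(t-t_0)^{1/(1+\alpha)}$.

**Lemma 6.1.** *Let $K^i$ be closed strictly convex solutions whose rescalings stay within $\eta_0$ of $\mathcal C$ on $[\tau_i,\tau_*]$, where $\tau_i\to-\infty$. Then a subsequence converges smoothly on compact sets to an ancient solution with convex track, defined for $\tau<\tau_*$.*

*Proof.* The sets contain any given ball at a fixed early time, and they contain the origin until $\tau_*$. The concavity of the support function therefore bounds $\gamma$ above and below by positive constants on compact sets. By (E), we also have $|A|\le Cf$.

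The Krylov–Safonov estimate gives a Hölder bound for the speed. The Evans–Krylov–Caffarelli estimate [CC], applied on each slice to the convex or concave equation $f(A)=\gamma^{1/\alpha}$, gives a Hölder bound for $A$. The Schauder estimates then bound all derivatives.

The tracks are convex in the variable $(t-t_i)^{1/(1+\alpha)}$. After an affine normalization this variable converges to $t$, so the limit track is convex. ∎

**Proposition 6.2.** *Let $K^0$ converge exponentially, with convex track if $\alpha<1$. Let $\varphi\ne0$ be one of the following eigenfunctions:*

- *$\varphi_S$ with $S\ge0$, when $\alpha>1$;*
- *a linear function of $y$;*
- *a spherical harmonic of degree $\ell\ge2$ with $\alpha<\alpha_\ell$.*

*Then there is an exponentially convergent solution $K$ with convex track such that $v-v^0$ has leading term $\varphi$.*

*Proof.* Let $\lambda$ be the eigenvalue of $\varphi$. Split $\mathcal P=\mathcal P_-\oplus\mathcal P_\lambda\oplus\mathcal P_+$ according as the eigenvalue is below, equal to or above $\lambda$. For $\psi\in\mathcal P_+$ we can write $\varphi+\psi=p(y)+Y(\omega)$, where $p$ is a concave polynomial of degree at most two.

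*Step 1. Initial data.* Let $\tau_0$ be very negative, $\varepsilon=e^{\lambda\tau_0}$ and $|\psi|\le2$. Let $\mathsf g$ be the Minkowski functional of $\widehat K^0_{\tau_0}$. Fix $M$ so large that $M+Y$ is always the support function of a convex body $Z\subset\mathbb R^{m+1}$. The set
$$(1-\varepsilon M)\,\{X:\mathsf g(X)\le1+\varepsilon p(y)\}+\varepsilon Z$$
is convex. By (2.3), it is within $C\varepsilon$ of $\widehat K^0_{\tau_0}$. Locally, its graph function is $v^0+\varepsilon(\varphi+\psi+o(1))$ as $\tau_0\to-\infty$.

We intersect this set with a large ball and regularize its support function. This gives smooth closed strictly convex initial data, continuous in $\psi$, at a further distance $o(\varepsilon)$. Let $K^\psi$ be the solution starting from these data at $\tau_0$. We compare it with $K^0$.

*Step 2. The first two units of time.* By Proposition 3.1(a), $\mathcal D\le C\varepsilon$ on $[\tau_0,\tau_0+2]$. By interior estimates, the limits of $\varepsilon^{-1}w(\cdot,\tau_0+\sigma)$ as $\tau_0\to-\infty$ solve $\partial_\sigma w=\mathcal Lw$ for $\sigma>0$, and they have polynomial growth.

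These limits attain the initial value $\varphi+\psi$. Indeed, let $P$ be a smooth function on a bounded part of the cylinder. For large $C_P$, the functions $v^0+\varepsilon(P\pm C_P\sigma)$ are a strict supersolution and a strict subsolution, and they serve as barriers.

Hence the limit is $e^{\sigma\mathcal L}(\varphi+\psi)$. We use Lemma 4.1 with $\eta=Ce^{c\tau}$, where $c<\lambda$ is small, and we write $e^{-\lambda\tau}\xi=\xi_-+\xi_\lambda+\xi_+$. At time $\tau_0+2$, uniformly in $\psi$,
$$\xi_-=o(1),\qquad\xi_\lambda=\varphi+o(1),\qquad\xi_+=e^{2(\mathcal L-\lambda)}\psi+o(1),\qquad D\le C|\xi| .$$

*Step 3. Shooting.* Fix a very negative $\tau_*$, independent of $\tau_0$. Follow the solution for $\tau\le\tau_*$ as long as $|\xi_+|\le1$ and $|\xi_-|+|\xi_\lambda-\varphi|\le1$. By (4.3), $D\le Ce^{\lambda\tau}$ there, so the hypotheses of Lemma 4.1 persist. By (4.1), for some $c'>0$,
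$$|\xi_-|'\le-c'|\xi_-|+Ce^{c\tau},\qquad|\xi_\lambda'|\le Ce^{c\tau},\qquad|\xi_+|'\ge c'|\xi_+|-Ce^{c\tau}.$$
Thus $|\xi_-|+|\xi_\lambda-\varphi|\le o(1)+Ce^{c\tau}<1$. The solution can leave the region only through $|\xi_+|=1$, and it does so transversally.

Suppose that every $\psi$ reaches $|\xi_+|\ge1$ before $\tau_*$. Evaluating $\xi_+/|\xi_+|$ at the first such time in $[\tau_0+2,\tau_*)$ gives a continuous map from the ball $\{|\psi|\le2\}$ to the unit sphere of $\mathcal P_+$. On the boundary of the ball this time is $\tau_0+2$, so the map has degree one there. This is impossible. Hence some $\psi$ stays in the region until $\tau_*$.

Let $\tau_0\to-\infty$ and apply Lemma 6.1. The limit satisfies $D\le Ce^{\lambda\tau}$ and $\xi_\lambda=\varphi+O(e^{c\tau})$. By Proposition 4.5, its leading term is $\varphi$. ∎

*Proof of Theorem A(3).* Proposition 6.2, applied to the cylinder and $\varphi_S$, gives a solution with matrix $S$. If $S=0$, we take the cylinder itself. Center this solution as in Section 5.2, and let $b_0\in\ker S$ be its vector.

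If $b_0\neq b$, apply Proposition 6.2 to this solution with $\varphi=\langle b-b_0,y\rangle$. The change in $v$ is $O(e^{\alpha\tau})$, so $S$ is unchanged. By (5.3), the new vector is $b$. ∎

*End of the proof of Theorem B(2).* Given $K^0$ with vector $b$, and given $Y$ with eigenvalue $\lambda$, Proposition 6.2 provides a solution whose difference from $K^0$ has leading term $Y$. Let $b'$ be its vector.

Suppose that $b'\ne b$. By (5.3), $\nabla_yw$ has exact order $e^{\alpha\tau}$, whereas $\nabla_yw=o(e^{\lambda\tau})$. Hence $\alpha>\lambda$. A second application of Proposition 6.2, with $\varphi=\langle b-b',y\rangle$, corrects the vector and does not affect the leading term. ∎

## 7. Uniqueness of the bowl

In this section we prove Theorem C. Here $k=1$, $m=n-1$ and $\alpha_2=\frac{n-1}{n+1}$. Let $K_t=\{x_{n+1}\ge u+t\}$, with the vertical direction as the axis. Then
$$\widehat K_\tau=\{(y,z):(1+\alpha)e^{(1+\alpha)\tau}u(e^{-\tau}z)\le1+(1+\alpha)e^{\alpha\tau}y\}.$$
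If $u/u_B\to1$, then $\widehat K_\tau\to\mathcal C$. The small perturbation theorem, applied near $y=0$, shows that $\kappa/|\kappa|\to\kappa_*/|\kappa_*|$ at infinity on the graph. So $K$ is uniformly parabolic. By (1.1), the bowl converges exponentially.

Both $K$ and the bowl satisfy (5.2) with $b=e_{n+1}$. Suppose that $K$ also converges exponentially and is not the bowl. By Lemma 5.1, the leading term of their difference is then a spherical harmonic $Y(\omega)$.

*Proof of part 1.* By (1.1) and the hypothesis, the radial functions of corresponding level sets of $u$ and $u_B$ differ by $o(1)$. Hence $w=o(e^\tau)$ locally, and $K$ converges exponentially. The only spherical harmonics with eigenvalue greater than $1$ are the constants. So $K$ is a time shift of the bowl, that is, $u-u_B$ is constant. ∎

*Proof of part 2.* Proposition 4.4 applies, including when $\alpha=1$. Since $\alpha>\alpha_2$, the harmonic $Y$ has degree at most one. A horizontal translation and a time shift then identify $K$ with the bowl. ∎

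*Proof of part 3.* Apply Proposition 6.2 to the bowl and a nonzero harmonic of degree two, and correct the vector $b$ as at the end of Section 6. These steps use only exponential convergence, so they apply for every $\alpha<\alpha_2$.

The result is a convex translator with velocity $e_{n+1}$ whose rescalings converge to $\mathcal C$. It sweeps out all of space, so it is an entire graph, and $u/u_B\to1$. Its difference from the bowl has a leading term of degree two, so it is not a translate of the bowl. By the uniqueness of the bowl among rotational graphs [Re], it is not rotationally symmetric. ∎

## 8. Further directions

Theorems A and B do not treat $\alpha=1$, where the quadratic polynomials are neutral. Our results also assume that the cylinder moves, so they exclude degenerate speeds such as the Gauss curvature. We end with two further questions.

**Open Problem 8.1.** What happens at $\alpha=\alpha_\ell$? In particular, does Theorem C(2) hold at $\alpha=\frac{n-1}{n+1}$? The harmonics of degree $\ell$ are then neutral, and the answer may depend on the higher derivatives of $\gamma$ at $\kappa_*$.

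**Open Problem 8.2.** Which entire convex translators are asymptotically cylindrical? Suppose that $\alpha_2<\alpha<1$ and that an entire convex translator contains no line and is not the bowl. By Theorem B, its blow-down cannot be the corresponding round cylinder. Can it be a cylinder over a non-round self-shrinker?
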